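\documentclass[12pt,oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm,bottom=3cm,left=3cm,right=2.5cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Rational points on superelliptic curves]{Uniform bounds for rational points on superelliptic curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lower the uniform exponent $2/d$ for rational points of bounded height on curves of degree $d$ birational to $y^p=f(x)$, by a proportion which decays at most logarithmically with the genus. For non-singular plane curves $ax_2^p=F(x_0,x_1)$ of large prime degree, the exponent falls from $2/p$ to $(16/27+o(1))/p$.
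\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Let $C\subset\PP^k$ be a geometrically integral curve over $\Q$ of degree $d$ and geometric genus $g\geq1$, and put
$$N(B):=\sharp\{P\in C(\Q):H(P)\leq B\},$$
where $H$ is the naive height. We call $C$ \emph{superelliptic of type} $(p,n)$ if it is birational over $\Q$ to a curve $y^p=f(x)$ with $p$ prime, and $x$ has $n$ branch points in $\PP^1(\overline\Q)$. Then $2g=(p-1)(n-2)$. No assumption is made on the factorization of $f$. When $g=1$ we always take $(p,n)=(2,4)$, which is possible as soon as $C$ has a non-singular rational point.

For $0\leq t<1$ we write
$$\Psi(t)=(1+\omega)\log(1+\omega)-\omega\log\omega,\qquad \omega=\frac12\Big(\frac1{\sqrt{1-t^2}}-1\Big).$$
This function is asymptotic to $\frac12t^2\log(1/t)$ as $t\to0$. We begin with an estimate involving the rank.

\begin{thm}\label{t1}
Let $C$ be superelliptic, and let $r$ be the Mordell--Weil rank of the Jacobian of its normalization. Then for $0<t<1/g$, $\ep>0$ and $B\geq1$ we have
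$$N(B)\ll e^{r(\Psi(t)+\ep)}B^{\frac2d(1-gt)+\ep},$$
with an implied constant depending only on $d,k,t$ and $\ep$.
\end{thm}

Our real concern is with bounds from which the rank has been eliminated. Heath-Brown \cite{HB} proved that $N(B)\ll B^{2/d+\ep}$ uniformly in $C$, and Walsh \cite{W} removed the $\ep$. The exponent $2/d$ is attained by rational curves, whereas in positive genus one expects $N(B)\ll B^\ep$ uniformly. Bounds of that strength are available for elliptic curves with suitable rational torsion \cite{BZ,Du}.

Without such hypotheses, Ellenberg and Venkatesh \cite{EV} obtained an exponent $2/d-\delta(d)$ with $\delta(d)>0$. Any saving below $1/110$ is admissible for non-singular cubics by Heath-Brown and Testa \cite{HT}, and Tran \cite{T} obtained any saving below $3/392$ for diagonal intersections of two quadrics. The usual descent bound for the rank of a general Jacobian loses a factor exponential in $g$. The savings derived from it are therefore minute when the genus is large, even if one uses the uniform Mordell theorem \cite{DGH}. For superelliptic curves we shall save a substantial part of the whole exponent.

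\begin{thm}\label{t2}
Let $C$ be superelliptic of type $(p,n)$, and put $\eta=\dfrac{\log p}{10\log(pn)}$. Then
$$N(B)\ll B^{\frac2d(1-\eta)+\ep},$$
with an implied constant depending only on $d,k$ and $\ep$.
\end{thm}

The proportion saved is thus $\gg1/\log g$ for all hyperelliptic curves, and it is at least $1/20$ whenever $n\leq p$. We have not optimized the constant $10$, but the theorem already gives $B^{29/60+\ep}$ for every non-singular intersection of two quadrics in $\PP^3$. The gain is largest when $p$ is large.

\begin{thm}\label{t3}
Let $p\geq5$ be a prime and let $C\subset\PP^2$ be given by $ax_2^p=F_0(x_0,x_1)$, where $a$ is a non-zero integer and $F_0$ is an integral binary form of degree $p$ with non-zero discriminant. Then
$$N(B)\ll B^{\gamma_p},\qquad \gamma_p=\frac{16+12/\log p}{27(p-4)},$$
with an implied constant depending only on $p$. In particular $N(B)\ll B^{1/p}$ for $p\geq17$.
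\end{thm}

For general $F_0$ we know of no earlier bound with exponent $(2-c)/p$ and $c>0$ independent of $p$. These results do not reach the conjectural bound $B^\ep$, and they do not cover curves which are not superelliptic.

We take from Helfgott and Venkatesh \cite{HV}, and from \cite{EV}, the idea of separating points in the Mordell--Weil lattice by a congruence and then applying the packing bound of Kabatiansky and Levenshtein \cite{KL}. What makes it efficient in large genus is Theorem \ref{large}, which shows that a large rank forces the points to be far apart. Behind that theorem lies an elementary superelliptic analogue of Mumford's inequality \cite{M} and of the lower bounds for the dualizing sheaf in \cite{Z,C}. It is combined with a descent by the isogeny $1-\zeta_p$, as in \cite{PS}. This descent gains a factor $\log p$, which makes up for the logarithm in $\Psi$.

\section{\textbf{Proof of Theorem 1.1}}

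Put $b=\log B$ and fix a small $\ep>0$. We may suppose that $B$ is large in terms of $d,k,\ep$, and that $N(B)\geq B^{A\ep}$ for a large constant $A=A(d,k)$. In the proofs, implied constants depend only on $d$ and $k$ unless indicated, and all $o$-terms are uniform in $C$. Note that $p$ and $n$ are bounded in terms of $d$. We write $X$ for the normalization of $C$, $J$ for its Jacobian and $h$ for the absolute logarithmic height.

Our first task is to find an equation of small height.

\begin{lem}\label{model}
The curve $X$ has an equation
$$y^p=f(x)=\prod_{i=1}^n(x-\theta_i)^{m_i}\in\Z[x],\qquad 0<m_i<p,\quad p\mid\deg f,$$
with distinct $\theta_i$ satisfying $h(\theta_i)\ll b$. Put $F(x)=\prod_i(x-\theta_i)$. There are also a birational morphism $\phi$ from $X$ onto a plane curve of degree $d$, a set $S\subset X(\Q)$ with $\sharp S\gg N(B)$, and a finite set $\Sigma$ of places of $\Q$, with the following properties.

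\emph{(a)} The function $x$ is finite and injective on $S$. For $P\in S$ we have $y(P)\neq0$, $h(x(P))+h(y(P))\ll b$ and $H(\phi(P))\ll B$.

\emph{(b)} The set $\Sigma$ contains $\infty$, $p$ and the primes dividing the discriminant of $F$. Its primes satisfy $\sum_{\ell\in\Sigma}\log\ell\ll b$.

\emph{(c)} The normalization $\X$ of the projective $x$-line over $\Z[1/\Sigma]$ in $\Q(X)$ is smooth, and $\phi$ extends to a morphism $\X\to\PP^2$.
\end{lem}

\begin{proof}
A linear projection with bounded integer coefficients maps $C$ birationally onto a plane curve $G=0$ of degree $d$ (see \cite[Section 3]{BHS}). We take $G$ primitive. As it has more than $d^2$ zeros of height $O(B)$, its coefficients are $B^{O(1)}$ by \cite[Theorem 4]{HB}. We discard $O(1)$ of our points and regard the others as non-singular points of $G=0$.

If $g=1$, we choose the function $x$ of degree $2$ to be ramified at one of these points, say $P_4$. In all cases we compose $x$ with an element of $\mathrm{PGL}_2(\Q)$ so that it takes the values $0,1,\infty$ at three unramified points $P_1,P_2,P_3$ of our set. We claim that
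\begin{equation}\label{ht}
h(w)\ll b+h(P)
\end{equation}
whenever $P$ is a non-singular algebraic point of $G=0$ and $w$ is either $x(P)$ or a branch point of $x$.

Consider all tuples $(G,(P_i),P;w)$ over $\overline\Q$ which arise in this way from a cyclic cover of type $(p,n)$. They form a constructible set, because the maps involved can be written with polynomials of bounded degree. The projection forgetting $w$ has finite fibres. For $g\geq2$ this is because the automorphism group is finite, and for $g=1$ it is because the $P_i$ determine $x$. By Noetherian induction, $w$ is therefore a zero of a non-zero binary form whose coefficients are polynomials in the coordinates of $(G,(P_i),P)$, taken from a finite list depending only on $d$. This gives \eqref{ht}.

We may take $f$ to be a polynomial with multiplicities less than $p$. Since there is an unramified rational point above $\infty$, we have $p\mid\deg f$ and may take $f$ monic. On multiplying $x$ by an integer of size $B^{O(1)}$ and rescaling $y$ we get $f\in\Z[x]$. We obtain (a) by removing $O(1)$ further points and keeping one point for each value of $x$.

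Let $\ell$ be a prime dividing neither $p$ nor the discriminant of $F$. Over $\Z_\ell$ the cover is \'etale away from $F=0$. After an unramified extension, it has near $x=\theta_i$ an equation
\begin{equation}\label{loc}
w^p=(x-\theta_i)\cdot(\text{unit}),\qquad w=y^j(x-\theta_i)^{(1-jm_i)/p},
\end{equation}
where $jm_i\equiv1\pmod p$. Hence $\X$ is smooth at $\ell$.

It remains to extend $\phi$. After a bounded substitution from $\mathrm{SL}_3(\Z)$ we may assume that $G(0,0,1)\neq0$ and that the lines $x_0=0$ and $x_1=0$ avoid the singular points. We may also assume that the values of $x$ at the zeros and at the poles of $\psi=x_1/x_0$ form two disjoint subsets of $\overline\Q$. These values have height $O(b)$ by \eqref{ht}. We add to $\Sigma$ the primes above which two distinct elements among these values and $\infty$ become congruent, and the primes at which $G(0,0,1)$ or $\psi(P_3)$ is not a unit. Then (b) holds.

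On $\X$ the horizontal zero and polar divisors of $\psi$ are now disjoint from each other and from the section $P_3$. The divisor of $\psi$ has no vertical part, since $\psi(P_3)$ is a unit. So $\psi$ is a morphism to $\PP^1$. As $G$ is monic in $x_2$ up to a unit and $\X$ is normal, $\phi$ extends as well.
\end{proof}

By (b) we have $\sharp\Sigma\ll b/\log b$. It follows that the number of integer vectors $(k_\ell)$ with
\begin{equation}\label{vectors}
\sum_{\ell\in\Sigma}|k_\ell|\log\ell\ll b
\end{equation}
is $B^{o(1)}$, since it is at most $B^{O(\alpha)}\big(2/(1-2^{-\alpha})\big)^{\sharp\Sigma}$ for every $\alpha>0$.

We extend each absolute value $|\cdot|_v$ to $\overline\Q$. For $P\in S$ we put
$$\nu(P)=\sum_{\ell\notin\Sigma}\log^+|x(P)|_\ell,\qquad \Lambda(P)=n\nu(P)-\sum_{\ell\notin\Sigma}\log|F(x(P))|_\ell .$$
These are the logarithms of the parts prime to $\Sigma$ of the denominator of $x(P)$ and of the numerator of $F(x(P))$. Both are $O(b)$. For a subset $U\subset S$ with at least two elements, let
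$$\rho_v(U)=\max_{P,Q\in U}|x(P)-x(Q)|_v,\qquad V(U)=\prod_{v\in\Sigma}\rho_v(U).$$
Finally, put $\kappa_\infty=1/4$, $\kappa_p=p^{-3}$ and $\kappa_\ell=1$ for the other primes. We now pass to a subset which is homogeneous at the places in $\Sigma$.

\begin{lem}\label{cluster}
There is a subset $U_0\subset S$ with $\sharp U_0\geq N(B)B^{-O(\ep)}$ such that, with $\rho_v=\rho_v(U_0)$, the following hold.

\emph{(a)} Each of $\nu(P)$ and $\Lambda(P)$ varies by at most $1$ on $U_0$.

\emph{(b)} We have $\rho_v\leq\kappa_v|x(P)-\theta_i|_v$ for all $v\in\Sigma$, all $P\in U_0$ and all $i$.

\emph{(c)} For distinct $P,Q\in U_0$ the quantity
$$\delta(P,Q)=\sum_{v\in\Sigma}\log\frac{\rho_v}{|x(P)-x(Q)|_v}$$
satisfies $0\leq\delta(P,Q)\ll b$. For each $P$ it exceeds $\ep b$ for at most $B^{-\ep^2+o(1)}\sharp U_0$ points $Q$.
\end{lem}

\begin{proof}
We sort the points by the integer parts of $\nu(P)$ and $\Lambda(P)$. For each $v\in\Sigma$ we also sort them by the index of a root nearest to $x(P)$ and by the distance to this root, recorded exactly at the primes and dyadically at infinity. The valuations which occur have bounded denominators, so there are $B^{o(1)}$ classes by \eqref{vectors}. A further subdivision into $O(1)$ parts at $p$ and at $\infty$ gives a set $S_1$ with $\sharp S_1\geq N(B)B^{-o(1)}$ which satisfies (a) and (b).

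Every $U\subset S_1$ with at least two elements has $|\log V(U)|\ll b$. The upper bound for $V(U)$ comes from (b), and the lower bound from any one pair of points. Let $U_0$ maximize $V(U)^{-\ep}\sharp U$ among these sets. Comparison with $S_1$ shows that $U_0$ has the stated size.

Fix $P\in U_0$ and sort the remaining points $Q\in U_0$ by the numbers $|x(P)-x(Q)|_v$, again dyadically at infinity. There are $B^{o(1)}$ classes. If a class $U'$ contains a point with $\delta(P,Q)>\ep b$, then $V(U'\cup\{P\})\leq4B^{-\ep}V(U_0)$. By maximality $\sharp U'\leq4B^{-\ep^2}\sharp U_0$, and (c) follows.
\end{proof}

Fix $P_0\in U_0$ and set
$$\nu=\nu(P_0),\qquad\Lambda=\Lambda(P_0),\qquad \xi=2\nu+\log V(U_0),\qquad M=\frac{p-1}p\Lambda-\xi .$$
All these numbers are $O(b)$. For distinct $P,Q\in X(\Q)$ let $(P\cdot Q)_\ell$ be the intersection multiplicity at $\ell$ of the corresponding sections of $\X$, and put
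$$I(P,Q)=\sum_{\ell\notin\Sigma}(P\cdot Q)_\ell\log\ell .$$
Congruent points have congruent $x$-coordinates, so that $0\leq I(P,Q)\ll b$ on $S$. Let $\|\cdot\|$ be the N\'eron--Tate norm on $J(\Q)\otimes\R\cong\R^r$, normalized as in \eqref{FH} below. The proof of the next lemma is postponed to Section 5.

\begin{lem}\label{dist}
The set $U_0$ can be divided into at most $p^{\sharp\Sigma}$ parts so that any two distinct points $P,Q$ of the same part satisfy
$$M+I(P,Q)-O(1)\leq\tfrac12\|P-Q\|^2\leq M+I(P,Q)+\delta(P,Q)+O(1).$$
\end{lem}

Let $U$ be the largest part. Then $\sharp U\geq B^{-o(1)}\sharp U_0\geq B^\ep$. Let $\tau$ be the mean of $I(P,Q)$ over pairs of distinct points of $U$. The corresponding mean of $\delta(P,Q)$ is $O(\ep b)$ by Lemma \ref{cluster}(c). We estimate $\tau$ by two applications of the determinant method.

\begin{lem}\label{det}
We have $\tau\leq2b/d+O(\ep b)$ and $\tau\leq\xi/p+O(\ep b)$.
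\end{lem}

\begin{proof}
Let $f_1,\dots,f_s$ be sections of a line bundle on $\X$ which are linearly independent over $\Q$. The determinant $\det(f_j(P_i))$ is a section on the regular scheme $\X^s$ which vanishes along each diagonal. Its value at $s$ distinct rational points, in integral trivializations, therefore has $\ell$-adic valuation at least $\sum_{i<j}(P_i\cdot P_j)_\ell$ for $\ell\notin\Sigma$.

In the cases below, $s$ and the degree of the bundle are $O_\ep(1)$. Choosing the points one at a time, we see that the determinant vanishes for a proportion $O_\ep(1/\sharp U)$ of the $s$-tuples in $U$. As $I(P,Q)\ll b$, it suffices to prove both bounds for the mean of $I(P_i,P_j)$ within a tuple whose determinant $\Delta$ is non-zero. Put $m=\lceil1/\ep\rceil$.

First take monomials of degree $m$ which form a basis modulo the equation of $\phi(X)$. Then $s=dm+O(1)$, and $\Delta$ is an integer of size $O_\ep(B^{sm})$. Hence
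$$\sum_{i<j}I(P_i,P_j)\leq smb+O_\ep(1).$$
Division by $\binom s2$ gives the first bound.

Next take the $s=p(m+1)$ functions $x^\alpha y^\beta$ with $0\leq\alpha\leq m$ and $0\leq\beta<p$, and let $\Delta$ be the determinant of their values. They are sections of $x^*\mathcal O(m+\deg f)$ on $\X$, so that
$$\sum_{\ell\notin\Sigma}\log|\Delta|_\ell\leq(m+\deg f)\sum_i\nu(P_i)-\sum_{i<j}I(P_i,P_j).$$
Expand $\Delta$ along the $p$ blocks of columns with fixed $\beta$. Each term is a monomial in the $y(P_i)$ times a product of $p$ Vandermonde determinants of order $m+1$. Therefore
$$\sum_{v\in\Sigma}\log|\Delta|_v\leq p\binom{m+1}2\log V(U_0)+O(sb).$$
The product formula now yields $\sum_{i<j}I(P_i,P_j)\leq\frac12sm\xi+O(sb)$, which gives the second bound.
\end{proof}

Let $K$ be the \'etale algebra $\Q[x]/(F)$, and let $D$ be the absolute value of the discriminant of its maximal order. All primes dividing $D$ lie in $\Sigma$, and $\log D\ll b$.

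\begin{lem}\label{disc}
We have
$$M\geq(g-1)\tau+\frac{(p-1)\log D}{2p(n-1)}-O(\ep b).$$
\end{lem}

\begin{proof}
Put $\lambda_i=1/(x(P_0)-\theta_i)$ and consider the non-zero rational number
$$\Gamma=\prod_{i\neq j}(\lambda_i-\lambda_j)=\pm\frac{\operatorname{disc}F}{F(x(P_0))^{2n-2}}.$$
For a prime $\ell\in\Sigma$ choose $a_\ell\in\Q$ with $|a_\ell|_\ell=\rho_\ell$. By Lemma \ref{cluster}(b), the numbers $a_\ell\lambda_i$ are the conjugates of an integral generator of the algebra $K\otimes\Q_\ell$. The discriminant of this generator is divisible by $D$, that is,
$$\rho_\ell^{n(n-1)}|\Gamma|_\ell\leq|D|_\ell .$$
The same lemma gives $\rho_\infty^{n(n-1)}|\Gamma|_\infty\leq1$. Moreover $\sum_{\ell\notin\Sigma}\log|\Gamma|_\ell=(2n-2)(\Lambda-n\nu)$. By the product formula,
$$\frac2n\Lambda\geq\xi+\frac{\log D}{n(n-1)}.$$
Since $(p-1)n-2p=2g-2$, we obtain
$$M\geq\frac{g-1}p\,\xi+\frac{(p-1)\log D}{2p(n-1)}.$$
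It remains to insert the second bound of Lemma \ref{det}.
\end{proof}

We map $U$ to $\R^r$ by $P\mapsto P-P_0$. The mean square distance of these vectors from their centroid is at most the mean of $\frac12\|P-Q\|^2$ over distinct pairs. By Lemma \ref{dist} this is $M+\tau+O(\ep b)$. We now define
\begin{equation}\label{Tdef}
T=M+\tau+A_1\ep b,
\end{equation}
where $A_1=A_1(d,k)$ is so large that the mean square distance is at most $T-\ep b$ and that, by Lemma \ref{disc},
\begin{equation}\label{Tlow}
T\geq g\tau+\frac{(p-1)\log D}{2p(n-1)}+\ep b.
\end{equation}

We shall use the theorem of Kabatiansky and Levenshtein \cite{KL} (see also \cite[Section 3]{HV}) in the following form. For $0<t<1$, a set of unit vectors in $\R^j$ with pairwise inner products at most $t$ has $O_{t,\ep}(e^{j(\Psi(t)+\ep)})$ elements. Since $\Psi$ is continuous and the condition weakens as $t$ grows, the bound is uniform for $t$ in a compact subset of $[0,1)$.

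\begin{prop}\label{main}
Fix $t_1<1$. If $B$ is sufficiently large, then for all $0\leq t\leq t_1$ we have
$$\log N(B)\leq r(\Psi(t)+\ep)+\max(0,\tau-tT)+O(\ep b).$$
\end{prop}

\begin{proof}
By Markov's inequality, a proportion at least $\ep b/T\gg\ep$ of the points of $U$ lie within distance $\sqrt T$ of the centroid. We move the centroid to the origin and add one coordinate, so as to place these points on the sphere of radius $\sqrt T$ in $\R^{r+1}$. No distance is decreased by this.

Put $Y=\exp\big(\max(0,\tau-tT)+(A_1+1)\ep b\big)$. Since $Y\geq B^\ep$, there is a prime $q\notin\Sigma$ in $[Y,2Y]$. Our points fall into at most $\sharp\X(\F_q)\leq p(q+1)$ classes modulo $q$. Two distinct points of one class have $I(P,Q)\geq\log q$, so that
$$\tfrac12\|P-Q\|^2\geq M+\log Y-O(1)\geq(1-t)T$$
by Lemma \ref{dist} and \eqref{Tdef}. The associated unit vectors thus have inner product at most $t$. Each class therefore has $O_{t_1,\ep}(e^{r(\Psi(t)+\ep)})$ elements. As $\sharp U\geq N(B)B^{-O(\ep)}$, the proposition follows.
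\end{proof}

If $t<1/g$, then $\max(0,\tau-tT)\leq(1-gt)\tau$ by \eqref{Tlow}. We combine this with the first bound of Lemma \ref{det} and rescale $\ep$ to obtain Theorem \ref{t1}.

\section{\textbf{Savings for curves of large rank}}

So far we have ignored the term $\log D$ in \eqref{Tlow}. In this section we convert it into a multiple of the rank. Put
$$R=\frac{p(n-1)}{\log p}.$$

\begin{thm}\label{large}
With the notation of Section 2, we have $T\geq g\tau+r/R$.
\end{thm}

In view of \eqref{Tlow}, this is a consequence of the following descent estimate.

\begin{lem}
We have $r\log p\leq\frac12(p-1)\log D+o(b)$.
\end{lem}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity, let $L=\Q(\zeta)$, and let $\sigma$ be the automorphism $(x,y)\mapsto(x,\zeta y)$. Since $1+\sigma+\dots+\sigma^{p-1}$ vanishes on $J$, the group $J(L)$ is a finitely generated $\Z[\zeta]$-module. The Galois group of $L$ acts semilinearly on the $L$-vector space $J(L)\otimes\Q$, with invariants $J(\Q)\otimes\Q$. This space therefore has dimension $r$ over $L$.

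Put $\pi=1-\sigma$, and let $\mathcal G$ be the Galois group of the maximal extension of $L$ unramified outside $\Sigma$. As $J$ has good reduction outside $\Sigma$ and $p\in\Sigma$, the Kummer map gives
$$p^r\leq\sharp\big(J(L)/\pi J(L)\big)\leq\sharp H^1(\mathcal G,J[\pi]).$$

We recall the structure of $J[\pi]$ (compare \cite{PS}). Its order is $p^{2g/(p-1)}=p^{n-2}$. Let $W_i$ be the point above $\theta_i$. A divisor $\sum a_iW_i$ of degree zero defines an element of $J[\pi]$. If it is the divisor of a function, then that function is an eigenvector of $\sigma$, and so lies in $y^j\overline\Q(x)$ for some $j$. It follows that the divisor is principal exactly when $(a_i)$ is a multiple of $(m_i)$ modulo $p$. On comparing orders we get exact sequences of $\mathcal G$-modules
$$0\to\mathcal V\to\F_p^n\to\F_p\to0,\qquad 0\to\F_p\to\mathcal V\to J[\pi]\to0,$$
where $\F_p^n$ is the permutation module on the roots. Hence
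$$\dim H^1(\mathcal G,J[\pi])\leq\dim H^1(\mathcal G,\F_p^n)+1+\dim H^2(\mathcal G,\F_p).$$
We have $\F_p\cong\mu_p$ over $L$. The last term is thus $O(\sharp\Sigma)$, being controlled by the class group of $L$ and the local Brauer groups above $\Sigma$.

Write $K\otimes L$ as a product of fields $K_j$. By Shapiro's lemma, Kummer theory and the unit theorem,
$$\sharp H^1(\mathcal G,\F_p^n)\leq p^{O(\sharp\Sigma)}\prod_j\sharp\mathrm{Cl}(K_j).$$
The product of the absolute discriminants of the $K_j$ is $O(D^{p-1})$. Landau's upper bound for class numbers then gives $\prod_j\sharp\mathrm{Cl}(K_j)\leq D^{(p-1)/2}b^{O(1)}$. Since $\sharp\Sigma=o(b)$, the lemma follows.
\end{proof}

\section{\textbf{Uniform bounds for superelliptic curves}}

We can now prove Theorems \ref{t2} and \ref{t3}. Theorem \ref{large} shows in particular that $r\ll b$. Inserting it into Proposition \ref{main}, we get
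\begin{equation}\label{key}
\log N(B)\leq R(T-g\tau)\Psi(t)+\max(0,\tau-tT)+O(\ep b).
\end{equation}
Put $u=\tau/T$, so that $0\leq u<1/g$. We also need the inequality
\begin{equation}\label{psi}
\Psi(t)\leq\frac{t^2}{4(1-t^2)}\log\frac{4e}{t^2}.
\end{equation}
It follows from $\Psi(t)\leq\omega\big(1+\log(1+1/\omega)\big)$, since $\omega(1+\omega)=t^2/(4-4t^2)$ and $1+1/\omega\leq4/t^2$.

\begin{proof}[Proof of Theorem \ref{t2}]
Put $t_0=\eta/g\leq1/10$ and $\lambda=\log(pn)\geq\log8$. We have $n\geq3$, and $n\geq4$ if $p=2$, so that
$$Rt_0=\frac{2p(n-1)}{(p-1)(n-2)}\cdot\frac1{10\lambda}\leq\frac{0.6}{\lambda}.$$
Since $2g\leq pn$ and $1/\eta\leq15\lambda$, we also have
$$\log(4e/t_0^2)\leq1+2\lambda+2\log(15\lambda)\leq5.8\lambda .$$
The right-hand side of \eqref{psi}, divided by $t$, increases on $(0,1/10]$. Therefore
$$R\Psi(t)\leq\frac{0.6\cdot5.8}{3.96}\,t\leq0.9\,t\qquad(0\leq t\leq t_0).$$
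If $u\geq t_0$ we take $t=t_0$ in \eqref{key}. The main terms are then at most
$$t_0(T-g\tau)+\tau-t_0T=(1-\eta)\tau.$$
If $u<t_0$ we take $t=u$, and they are at most $0.9\,uT\leq(1-\eta)\tau$. In both cases the first bound of Lemma \ref{det} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Here $n=p$ and $2g=(p-1)(p-2)$, and the covering group acts by $x_2\mapsto\zeta x_2$. We may take the equation to be primitive. Then $|a|\leq B^{O(1)}$ as in Lemma \ref{model}, so we may include the prime factors of $a$ in $\Sigma$.

Let $(x_0,x_1,x_2)$ be coprime integer coordinates of $P_0$ on $C$, and let $\ell\notin\Sigma$. By \eqref{loc}, the numerator of $F(x(P_0))$ has $\ell$-adic valuation $pj$ for some integer $j$, and $P_0\equiv\sigma P_0\pmod{\ell^j}$ on $\X$. This congruence also holds in $\PP^2$ by Lemma \ref{model}(c). As $\ell$ cannot divide both $x_0$ and $x_1$, we find that $\ell^j$ divides $x_2$, which is non-zero. Thus $\Lambda\leq pb$. By \eqref{Tdef} and the second bound of Lemma \ref{det},
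$$T\leq(p-1)b+O(\ep b).$$

We now take $t=u$ in \eqref{key} and write $z=gu\in[0,1)$. By \eqref{psi},
$$\log N(B)\leq RT\,\frac{z^2(1-z)}{4(g^2-1)}\Big(\log(4eg^2)+2\log\frac1z\Big)+O(\ep b).$$
We have $z^2(1-z)\leq4/27$ and $z^2(1-z)\log(1/z)\leq z(1-z)^2\leq4/27$. Also $2g<p^2$ and $4(g^2-1)=p(p-3)(p^2-3p+4)$. Hence
$$\frac{\log N(B)}b\leq\frac{16+12/\log p}{27}\cdot\frac{(p-1)^2}{(p-3)(p^2-3p+4)}+O(\ep).$$
The last fraction is strictly smaller than $1/(p-4)$, so a small enough $\ep$ gives the exponent $\gamma_p$. Finally, $p\gamma_p$ decreases with $p$ and $17\gamma_{17}<0.99$.
\end{proof}

\section{\textbf{Proof of Lemma 2.3}}

We recall the formula of N\'eron, Faltings and Hriljac (see \cite{G}). For divisors $Z,Z'$ of degree zero on $X$, defined over $\Q$ and with disjoint supports, the positive definite N\'eron--Tate pairing is
\begin{equation}\label{FH}
\langle Z,Z'\rangle=-\sum_v(Z,Z')_v .
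\end{equation}
Suppose that the closure of $Z$ in a regular proper model over $\Z_\ell$ has degree zero on every vertical component. Then $(Z,Z')_\ell$ is $\log\ell$ times the intersection number of the closures of $Z$ and $Z'$. At infinity, $(Z,Z')_\infty$ is the value on $Z'$ of the logarithmic potential of $Z$ on $X(\mathbb C)$.

With $\sigma$ as in Section 3, put $P'=\sigma P+\dots+\sigma^{p-1}P$ for $P\in U_0$. This divisor is defined over $\Q$, and $P+P'$ is a fibre of $x$. For distinct $P,Q\in U_0$, the divisors $Z=P-Q$ and $Z'=P'-Q'$ have disjoint supports and their sum is principal. Hence
\begin{equation}\label{sum}
\|P-Q\|^2=\sum_v(Z,Z')_v .
\end{equation}
We treat the three kinds of places in turn. Each place in $\Sigma$ will require a subdivision of $U_0$ into at most $p$ parts.

\medskip
\noindent\textbf{Step 1:} primes outside $\Sigma$. We compute on the smooth model $\X$. The section $P$ can meet $P'$ only at a ramification point. There, the function $w$ in \eqref{loc} is a local parameter which $\sigma$ multiplies by a primitive $p$-th root of unity. So $(P\cdot P')_\ell=(p-1)\ord_\ell w(P)$, and
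$$\sum_{\ell\notin\Sigma}(P\cdot P')_\ell\log\ell=\frac{p-1}p\Lambda(P).$$
By the projection formula, $(P\cdot(Q+Q'))_\ell$ is the intersection multiplicity of $x(P)$ and $x(Q)$ on $\PP^1$. The product formula then gives
\begin{align*}
\sum_{\ell\notin\Sigma}(P\cdot Q')_\ell\log\ell&=\nu(P)+\nu(Q)+\sum_{v\in\Sigma}\log|x(P)-x(Q)|_v-I(P,Q)\\
&=\xi-\delta(P,Q)-I(P,Q)+O(1).
\end{align*}
The same holds with $P$ and $Q$ interchanged. Altogether,
\begin{equation}\label{good}
\frac12\sum_{\ell\notin\Sigma}(Z,Z')_\ell=M+I(P,Q)+\delta(P,Q)+O(1).
\end{equation}

\medskip
\noindent\textbf{Step 2:} primes in $\Sigma$. Let $a_\ell$ and $\lambda_i$ be as in the proof of Lemma \ref{disc}. In the coordinates $z=(x-x(P_0))/a_\ell$ and $w=y/y(P_0)$, the curve becomes
$$w^p=f_1(z):=\prod_i(1+a_\ell\lambda_iz)^{m_i}\in\Z_\ell[z].$$
By Lemma \ref{cluster}(b), each $|x(P)-\theta_i|_\ell$ is independent of $P\in U_0$. Thus $z(P)\in\Z_\ell$ and $w(P)\in\Z_\ell^*$.

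If $\ell\neq p$, let $\mathcal U$ be the affine scheme over $\Z_\ell$ given by this equation with $w$ inverted. It is finite \'etale of degree $p$ over an open part of the $z$-line. We divide $U_0$ according to the component of the special fibre through which a point passes.

If $\ell=p$, then $f_1=1+p^3f_2$ with $f_2\in\Z_p[z]$. Hence $w(P)\equiv\pm1\pmod{p^2}$, where the minus sign can occur only for $p=2$. We divide $U_0$ according to the sign and substitute $\pm w=1+p^2w_1$. The equation takes the form $w_1+pf_3(w_1)=f_2(z)$ with $f_3\in\Z[w_1]$. Let $\mathcal U$ be the scheme which it defines, again with $w$ inverted. Its special fibre is an affine line.

In either case $\mathcal U$ is smooth over $\Z_\ell$, and the points of one part extend to sections through a single component of its special fibre. By taking a projective closure and resolving its singularities, we embed $\mathcal U$ as an open subscheme of a regular proper model of $X$. The closure of $Z$ has degree zero on all vertical components of this model, so that
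$$(Z,Z')_\ell=\big((P\cdot P')+(Q\cdot Q')-(P\cdot Q')-(Q\cdot P')\big)\log\ell .$$
All four intersections take place inside $\mathcal U$.

For $\ell=p$ they vanish, because $w_1$ is not integral at the points of $P'$ and $Q'$. For $\ell\neq p$ the first two vanish since the cover is \'etale. By the projection formula, each of the other two lies between $0$ and $\ord_\ell(z(P)-z(Q))$. Summing over the primes in $\Sigma$, we get
\begin{equation}\label{bad}
-\delta(P,Q)\leq\frac12\sum_{\ell\in\Sigma}(Z,Z')_\ell\leq0 .
\end{equation}

\medskip
\noindent\textbf{Step 3:} the infinite place. Put $z=(x-x(P_0))/\min_i|x(P_0)-\theta_i|$. The inverse image in $X(\mathbb C)$ of the disc $|z|<1$ consists of $p$ disjoint discs, which are permuted cyclically by $\sigma$. We divide $U_0$ according to these discs. All its points have $|z|\leq1/4$ by Lemma \ref{cluster}(b).

Let $P$ and $Q$ lie in the same disc. Let $\mu$ be the difference of the uniform probability measures on the circles of radius $1/2$ about $P$ and $Q$ in that disc. Up to an absolute factor, the energy of $\mu$ on $X(\mathbb C)$ is the supremum of $|\int\varphi\,d\mu|^2$ over smooth functions $\varphi$ with Dirichlet integral at most $1$. The Dirichlet integral is conformally invariant, so the Poincar\'e and trace inequalities on the unit disc bound this supremum by an absolute constant.

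For $0<j<p$, the measures $\mu$ and $\sigma^j\mu$ are supported in different discs. By the mean value property, their mutual energy equals $(Z,\sigma^jZ)_\infty$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{inf}
(Z,Z')_\infty=O(1).
\end{equation}
Lemma \ref{dist} follows on inserting \eqref{good}, \eqref{bad} and \eqref{inf} into \eqref{sum}. \qed

\end{document}
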